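# More than half of the even modular L-functions do not vanish at the centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iwaniec and Sarnak showed that asymptotically at least half of the even newforms have non-zero central $L$-value, both for large level and on average over large weights. We pass this barrier. For weight 2 and every large prime level, and for level 1 and weights up to $K$, the proportion is at least $50.3\%$. The proof uses a mollifier longer than the square root of the conductor, together with the recently proved zero-free half-plane for Dirichlet $L$-functions.

## 1. Introduction

Let $H_k(q)$ be the set of normalized newforms of weight $k$ on $\Gamma_0(q)$. Normalize $L(s,f)=\sum\lambda_f(n)n^{-s}$ to have centre $1/2$. Let $H_k^+(q)$ be the set of even forms, those with root number $+1$. In level 1, a form is even exactly when $4\mid k$. Odd forms have $L(1/2,f)=0$, and almost all even forms are expected to have $L(1/2,f)\neq0$.

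**Previous results.** In prime level, positive proportions of non-vanishing were obtained by VanderKam [Va] and by Kowalski and Michel [KM]. Iwaniec and Sarnak [IS] obtained the proportion $1/2-o(1)$ of the even forms, with the lower bounds for $L(1/2,f)$ that appear in Theorem 1. They did so both for large level and on average over the weight; see also [KMV] and [BF]. They also showed that any constant larger than $1/2$ would rule out Landau–Siegel zeros. This motivated Balkanova and Frolenkov [BF], who obtained $1/5$ for a single large weight.

To my knowledge, the constant $1/2$ has been exceeded in these two families only under the generalized Riemann hypothesis, which gives $9/16$ [ILS]. Under that hypothesis, with an additional average over the level, one has $0.698$ [CLM].

**Theorem 1.**

(a) *For every sufficiently large prime $q$,*
$$\#\{f\in H_2^+(q): L(\tfrac12,f)\ge(\log q)^{-2}\}\ \ge\ 0.503\,\#H_2^+(q).$$

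(b) *For every sufficiently large $K$,*
$$\sum_{k\le K,\ 4\mid k}\#\{f\in H_k(1): L(\tfrac12,f)\ge(\log k)^{-2}\}\ \ge\ 0.503\sum_{k\le K,\ 4\mid k}\#H_k(1).$$

The winding quotient of $J_0(q)$ has dimension $\#\{f\in H_2(q):L(1/2,f)\ne0\}$, and it has finitely many rational points [KL]. Since $\#H_2^+(q)\sim\frac12\#H_2(q)$ [ILS, Cor. 2.14], we pass the previous constant $1/4$ in the following statement.

**Corollary.** *For every sufficiently large prime $q$, the Jacobian $J_0(q)$ has a quotient of Mordell–Weil rank $0$ over $\mathbb Q$ and of dimension at least $0.2515\dim J_0(q)$.*

By [IS], a proof of Theorem 1 must either use or establish the absence of Landau–Siegel zeros. What we prove here is an implication in the direction opposite to theirs: any zero-free half-plane breaks the barrier.

**Theorem 2.** *Let $0<\delta\le1/50$, and suppose that no Dirichlet $L$-function has a zero with $\Re s>1-4\delta$. Then both proportions in Theorem 1 have lower limit at least $\frac12+0.151\,\delta$.*

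OpenAI [OAI, Theorem 1.1] has proved that *no Dirichlet $L$-function, including $\zeta$, has a zero with $\Re s>7/8$*. Theorem 1 follows by taking $\delta=1/50$, for which the half-plane $\Re s>0.92$ already suffices. The work [OAI] is a recent preprint, accompanied by a Lean formalization. Theorem 2 does not depend on it. We have not optimized the constants, and we make no claim about a single weight in level 1.

**The method.** Let $X$ be the square root of the conductor. A mollifier of length $X$ gives the proportion $1/2$. Beyond that length, the second moment contains off-diagonal sums of the shape
$$\sum_h\sum_{m_1,m_2}\mu(m_1)\mu(m_2)\,\tau(m_1m_2-h),$$
in which we must save a power of $X$. We extend the mollifier beyond $X$ only on integers having a prime factor in a prescribed range. We then split $\tau$ into a short Ramanujan expansion and a remainder. The zero-free half-plane handles the first part. The prescribed prime turns the second part into a bilinear form, which we bound unconditionally. Finally we show that this restricted extension still gains in the main term.

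Several ideas have precedents. Mollifiers weighted by prime factors appear in Feng [Fe]. The passage from a bilinear form to a shifted convolution follows Pitt [Pi]. Power savings in the related Titchmarsh divisor problem, under the generalized Riemann hypothesis, are due to Drappeau [Dr] and to Assing, Blomer and Li [ABL]. The short Ramanujan expansion of $\tau$ is used in [PV2]. The diagonalization in §7 is Selberg's, as in [KM].

## 2. Notation and quoted results

We treat two families together. Write $L_f=L(1/2,f)$ and $\omega_f=\Gamma(k-1)/((4\pi)^{k-1}\langle f,f\rangle)$.

* **Case (L).** Here $q$ is a large prime, $X=\sqrt q$, $\kappa=1/2$, and $\mathbb E[A]=\sum_{f\in H_2(q)}\omega_fA(f)$.
* **Case (W).** Here $q=1$, $X=K$, $\kappa=1$, and $\mathbb E[A]=\sum_{4\mid k}\varpi_k\sum_{f\in H_k(1)}\omega_fA(f)$. The weights are $\varpi_k=\Psi(k/K)/\sum_{4\mid k'}\Psi(k'/K)$, where $\Psi\in C_c^\infty(0,\infty)$ is fixed, non-negative and non-zero.

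Petersson's formula reads
$$\mathbb E[\lambda_f(l)\lambda_f(n)]=1_{l=n}+8\pi^2\sqrt{ln}\sum_{q\mid c}\frac{S(l,n;c)}{c^2}\,\mathcal J\Big(\frac{4\pi\sqrt{ln}}c\Big),\tag{2.1}$$
where $t\mathcal J(t)=-J_1(t)$ in (L), and $t\mathcal J(t)=\sum_{4\mid k}\varpi_kJ_{k-1}(t)$ in (W). We use the bounds of Weil and Deligne freely, as well as $L_f\ge0$ [Gu].

The number $\varepsilon>0$ is arbitrarily small and may change from line to line. *Negligible* means $O_A(X^{-A})$ for every $A$. We write $l\sim L$ for $L<l\le2L$, and we set $\tau(-n)=\tau(n)$ and $\tau(0)=0$. The Ramanujan sum $r_c(n)=\sum_{d\mid(c,n)}d\mu(c/d)$ satisfies $|r_c(n)|\le(c,n)$.

For a function $w$ on an interval of integers, put
$$\|w\|=\max_l|w(l)|+\sum_l|w(l+1)-w(l)|.$$
This norm is submultiplicative. By partial summation, inserting a weight $w$ into an estimate valid for all subintervals costs a factor $\|w\|$.

We quote four results.

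**(A) The divisor function in progressions** [PV1]. For all integers $Q\ge1$ and $a$, and all $x\ge1$,
$$\sum_{\substack{1\le n\le x\\ n\equiv a\ (Q)}}\tau(n)=\frac xQ\sum_{c\mid Q}\frac{r_c(a)}c\Big(\log\frac x{c^2}+2\gamma-1\Big)+O\big((x^{1/3}+Q^{1/2})x^\varepsilon\big).$$

**(B) Sums of Kloosterman sums** ([DI, Theorem 9], with the bound $7/64$ of [KS]). Let $g$ be smooth and supported on $l\asymp L$, $n\asymp Y$, $c\asymp C$, with $\partial_l^i\partial_n^j\partial_c^kg\ll L^{-i}Y^{-j}C^{-k}$. If $Z=\sqrt{LY}/C\le1$, then
$$\sum_{q\mid c}\frac1c\sum_{l,n}a_lb_n\,g(l,n,c)S(l,n;c)\ll(qC)^\varepsilon Z^{-7/32}\Big(1+\frac Lq\Big)^{1/2}\Big(1+\frac Yq\Big)^{1/2}\|a\|_2\|b\|_2.$$

**(C) Kuznetsov's formula** [BF, Lemma 6.1]. For $4\mid k$ and $k\ge12$,
$$\sqrt l\sum_{f\in H_k(1)}\omega_f\lambda_f(l)L_f^2=2\tau(l)\Big(2\frac{\Gamma'}\Gamma\Big(\frac k2\Big)-\log(4\pi^2l)+2\gamma\Big)+8\sum_{h\le l/2}\tau(h)\tau(l-h)\,Q_{k/2-1}\Big(1-\frac{2h}l\Big).$$
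Here $h$ runs over integers of both signs, a term $h=l/2$ is halved, and $Q_n$ is the Legendre function of the second kind.

To match the notation of [BF], let $j=k/2$. The identity $\Phi_j(x)=4Q_{j-1}(2/x-1)$ is the hypergeometric expression for $Q_{j-1}$. Also $\phi_j(x)=4Q_{j-1}(1-2x)$. Indeed, by [BF, §5.1], both sides solve the same Legendre equation, have the same logarithmic singularity at $0$, and are invariant under $x\mapsto1-x$. The regular solution $P_{j-1}(1-2x)$ changes sign under that map.

**(D) Removing harmonic weights** ([KM, Proposition 2], [BF, Lemma 8.9]). Let $\mathcal H=H_2(q)$ and $x=q^{1/100}$, or let $\mathcal H=H_k(1)$ and $x=k^{1/100}$. Uniformly over subsets $\mathcal G\subset\mathcal H$,
$$\frac{\#\mathcal G}{\#\mathcal H}=\frac1{\zeta(2)}\sum_{f\in\mathcal G}\omega_f\sum_{de^2\le x}\frac{\lambda_f(d^2)}{de^2}+o(1).$$

## 3. Moments with long twists

This section uses no hypothesis on zeros.

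**Lemma 3.** *In case (W) there is $c_0>0$ such that $|\mathcal J(t)|/t+|\mathcal J'(t)|\ll e^{-X}$ for $0<t\le c_0X$. The supremum and total variation of $\mathcal J$ on $(0,X^{1.9}]$ are $O(X^{-2+\varepsilon})$.*

*Proof.* The first claim follows from the power series of $J_{k-1}$. For $c_0X\le t\le X^{1.9}$, use
$$t\mathcal J(t)=\frac1{2\pi}\int_{-\pi}^{\pi}\sum_{4\mid k}\varpi_ke^{i(k-1)\theta-it\sin\theta}\,d\theta.$$
By Poisson summation, the sum over $k$ is negligible unless $\theta$ is within $X^{-1+\varepsilon}$ of a multiple of $\pi/2$. Localize smoothly at that scale.

Near $\pm\pi/2$, the phase has first derivative $k-1-t\cos\theta\asymp X$ and higher derivatives $O(X^{1.9})$. These pieces are negligible by integration by parts. Near $0$ and $\pi$ we have $\sin\theta\ll X^{-1+\varepsilon}$, and we estimate trivially. The same argument applies after differentiating in $t$. Hence $t\mathcal J(t)\ll X^{-1+\varepsilon}$ and $(t\mathcal J(t))'\ll X^{-2+\varepsilon}$, and the lemma follows. ∎

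In case (L), the supremum and total variation of $\mathcal J$ on $(0,\infty)$ are $O(1)$.

**Lemma 4.** *For $l\le X^{1.1}$ we have $\mathbb E[\lambda_f(l)L_f]=2\kappa l^{-1/2}+O(l^{1/2}X^{-2+\varepsilon})$.*

*Proof.* Let $U$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By Mellin inversion and the functional equation,
$$L_f=\sum_n\lambda_f(n)n^{-1/2}U(n/X^{5/2})$$
up to a negligible error. By (2.1), the moment is therefore, up to a negligible error,
$$l^{-1/2}+8\pi^2\sqrt l\sum_{q\mid c}c^{-2}\sum_nS(l,n;c)\,\mathcal J\Big(\frac{4\pi\sqrt{ln}}c\Big)U\Big(\frac n{X^{5/2}}\Big).$$
Weil's bound disposes of $c>X^{20}$. For $c>1$, summing geometric series gives $\sum_{n\le x}S(l,n;c)\ll c\log c$. By partial summation, the terms $1<c\le X^{20}$ contribute $O(l^{1/2}X^{-2+\varepsilon})$. The factor $X^{-2}$ comes from $q\mid c$ in (L), and from Lemma 3 in (W).

The term $c=1$ occurs only in (W). By Lemma 3 we may replace its sum by an integral, with the same error. This gives
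$$l^{-1/2}\sum_{4\mid k}\varpi_k\int_0^\infty J_{k-1}(t)\,U\Big(\frac{t^2}{16\pi^2lX^{5/2}}\Big)dt.$$
The factor $U$ differs from $1$ only for $t\ge X^{5/4}$. In that range, each integration by parts using Bessel's equation saves $k^2/t^2\ll X^{-1/2}$. So $U$ can be removed at negligible cost. Finally, $\int_0^\infty J_{k-1}(t)\,dt=1$. ∎

Define $\mathcal R(l)$ by
$$\sqrt l\;\mathbb E[\lambda_f(l)L_f^2]=2\kappa\,\tau(l)\big(\log(X^2/l)+C_0\big)+\mathcal R(l).\tag{3.1}$$
In (L) we take $C_0=-\log4\pi^2$. In (W) we choose $C_0$ so that the first term is the average of the first term in (C). In both cases $C_0=O(1)$, and it is independent of $l$.

**Proposition 5.** *Let $1/2\le L\le X^{2.05}$ and $N=L/X^2$. There are functions $w_h$ on $(L,2L]$, indexed by $|h|\le LX^{0.055}$, with*
$$\|w_0\|\ll X^\varepsilon N^{1/2},\qquad\|w_h\|\ll X^\varepsilon\quad(h\ne0),\qquad\sum_{h\ne0}\|w_h\|\ll X^\varepsilon N,\tag{3.2}$$
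*such that, for any coefficients $a_l\ll X^\varepsilon$,*
$$\sum_{l\sim L}a_l\mathcal R(l)=\sum_h\sum_{l\sim L}a_lw_h(l)\tau(l-h)+O\big(LX^{-0.021+\varepsilon}(1+N)^{1/2}\big).$$

*Proof in case (W).* Put $G(x)=\sum_{4\mid k}\varpi_kQ_{k/2-1}(1-2x)$ for $x\le1/2$, $x\ne0$. Heine's integral for $Q_n$ gives
$$G(x)=\Re\int_0^\infty g(\xi)\,dv,\qquad g(\xi)=\sum_{4\mid k}\varpi_ke^{-k\xi/2},\qquad e^\xi=1-2x+2\sqrt{x^2-x}\,\cosh v,$$
where $\Re\xi\ge0$ and $0\le\Im\xi\le\pi/2$. For $x<-1$ the same integral gives $Q_{k/2-1}(1-2x)\ll(2|x|)^{-k/2}$. So the terms $h<-l$ in (C) are negligible.

Now let $-1\le x\le1/2$. In the stated region of $\xi$ we have $|1-e^{-2\xi}|\gg\min(1,|\xi|)$. Repeated summation by parts, together with the exponential decay in $\Re\xi$, gives
$$|g(\xi)|+|\xi g'(\xi)|\ll_A(1+X|\xi|)^{-A}.$$
We have $|e^\xi-1|\ge\sqrt{|x|}\cosh v$ and $|x\,\partial_xe^\xi|\ll\sqrt{|x|}\cosh v$. It follows that
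$$|\xi|\ge\log(1+\sqrt{|x|}\cosh v),\qquad|x\,\partial_x\xi|\ll|1-e^{-\xi}|\le|\xi|.$$
Hence
$$|G(x)|+|xG'(x)|\ll_A\int_0^\infty\Big(1+X\log\big(1+\sqrt{|x|}\cosh v\big)\Big)^{-A}dv.$$
This is $O(\log X)$ for $|x|\ge X^{-3}$, and negligible for $|x|\gg X^{-2+\varepsilon}$. We take $w_h(l)=8\tau(h)G(h/l)$ for $0<|h|\le X^\varepsilon N$, and $w_h=0$ otherwise.

*Proof in case (L).* For either root number, the approximate functional equation is
$$L_f^2=2\sum_{n\geq 1}\frac{\tau(n)\lambda_f(n)}{\sqrt n}V\Big(\frac{4\pi^2n}q\Big),\qquad V(t)=\frac1{2\pi i}\int_{(2)}(1-q^{-1-2s})\zeta(1+2s)\Gamma(1+s)^2t^{-s}\frac{ds}s.$$
We have $t^jV^{(j)}(t)\ll_{j,A}(1+|\log t|)(1+t)^{-A}$. Apply (2.1). The diagonal contributes $\tau(l)w^*(l)$ to $\mathcal R(l)$, where
$$w^*(l)=2V(4\pi^2l/q)-\log(q/4\pi^2l).$$
Moving the contour to $\Re s=-1/2$ shows that $\|w^*\|\ll N^{1/2}$. We include $w^*$ in $w_0$.

The rest of $\mathcal R(l)$ is
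$$-4\pi\sqrt l\sum_{q\mid c}\frac1c\sum_{n\geq 1}\frac{\tau(n)}{\sqrt n}V\Big(\frac{4\pi^2n}q\Big)S(l,n;c)J_1\Big(\frac{4\pi\sqrt{ln}}c\Big).$$
Insert smooth dyadic partitions $n\asymp Y$ and $c\asymp C$. We may assume $Y\le qX^\varepsilon$, and we have $C\gg q$. Thus $Z:=\sqrt{LY}/C\ll X^\varepsilon N^{1/2}$.

If $Z\le X^{-0.027}$, the factor $J_1$ has size $Z$ and does not oscillate. By (B), such a piece contributes $O((XC)^\varepsilon LZ^{25/32}(1+N)^{1/2})$ to $\sum a_l\mathcal R(l)$. Since $0.027\cdot25/32>0.021$, the sum of these pieces fits in the error term.

There remain $O(\log^2X)$ pieces with $Z>X^{-0.027}$. Let $V_Y(x)$ be $x^{-1/2}V(4\pi^2x/q)$ times the cutoff to $x\asymp Y$. Open the Kloosterman sum and apply Voronoi's formula [IK, §4.5] to the sum over $n$. We use
$$\sum_{q\mid c,\ c\asymp C}\frac{|r_c(h)|}c\ll\tau(h)\frac{(q,h)}q\quad(h\ne0),\qquad\sum_{0<|h|\le x}(q,h)\le4x.\tag{3.3}$$
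The main term of Voronoi's formula carries a factor $r_c(l)$. It contributes $O(X^\varepsilon Z(q,l)/q)$ to $\mathcal R(l)$, which fits in the error term. Apart from a constant and the cutoff in $c$, the dual sum is
$$\sum_{q\mid c,\ c\asymp C}\ \sum_{h\ne l}\frac{r_c(h)}c\,\tau(l-h)W_{c,h}(l),$$
where
$$W_{c,h}(l)=\frac{\sqrt l}c\int V_Y(x)\,J_1\Big(\frac{4\pi\sqrt{lx}}c\Big)\,\mathcal B\Big(\frac{(l-h)x}{c^2}\Big)dx.$$
Here $\mathcal B(t)=-2\pi Y_0(4\pi\sqrt t)$ for $t>0$, and $\mathcal B(t)=4K_0(4\pi\sqrt{|t|})$ for $t<0$. Set $W_{c,h}(h)=0$.

We claim that there is $H_Z\ll X^\varepsilon L/\min(Z,Z^2)$ such that the terms $|h|>H_Z$ are negligible, and
$$\|W_{c,h}\|\ll X^\varepsilon\min(1,Z^2)\qquad(|h|\le H_Z).\tag{3.4}$$
Recall that $Y_0(t)$ for $t>0$, and $J_1(t)$ for $t\gg1$, have the form $\sum_\pm e^{\pm it}A_\pm(t)$ with $t^jA_\pm^{(j)}(t)\ll_j t^{-1/2}$. The function $K_0$ does not oscillate and decays exponentially.

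*Suppose $Z\le X^{2\varepsilon}$.* Integration by parts, or the decay of $K_0$, restricts us to $|l-h|\le X^{6\varepsilon}C^2/Y$. Hence we may restrict to $|h|\ll X^{6\varepsilon}L/Z^2$. In this range, for fixed $x$, the factors $J_1$ and $\mathcal B$ have norms $X^{O(\varepsilon)}Z$ and $X^{O(\varepsilon)}$ as functions of $l$. Since $\sqrt L\,c^{-1}\int|V_Y|\ll X^\varepsilon Z$, we obtain (3.4).

*Suppose $Z>X^{2\varepsilon}$.* By integration by parts, only terms with $l-h>0$, with opposite phases in the two Bessel functions, and with $|\sqrt l-\sqrt{l-h}|\sqrt Y/C\le X^\varepsilon$ can matter. Hence we may restrict to $|h|\ll X^\varepsilon L/Z$, where $l-h\asymp L$. The product of the two amplitudes is $O(Z^{-1})$, and so is its image under $l\,\partial_l$. Applying $l\,\partial_l$ to the phase $4\pi\sqrt x(\sqrt l-\sqrt{l-h})/c$ gives $O(|h|Z/L)=O(X^\varepsilon)$. So (3.4) holds again.

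Now $H_Z\le LX^{0.055}$. By (3.3) and (3.4), the piece contributes to $w_h$, for $0<|h|\le H_Z$, a function of norm $O(X^\varepsilon\min(1,Z^2)(q,h)/q)$. These norms are $O(X^\varepsilon)$, and their sum is
$$\ll X^\varepsilon\min(1,Z^2)H_Z/q\ll X^\varepsilon N.$$
The contribution to $w_0$ has norm $\ll X^\varepsilon ZC/q\ll X^\varepsilon N^{1/2}$. ∎

## 4. The mollifier

From now on assume the hypothesis of Theorem 2. Fix $\alpha\in[0.999,1)$ and an integer $P\ge10$. Implied constants may depend on $\alpha$, $\delta$ and $P$. Put
$$\beta=1+\delta,\qquad\Theta=1-4\delta,\qquad\mathcal P=\prod_{p\le P}p,\qquad I=(X^{0.042},X^{0.21}].$$
Then $\sum_{p\in I}1/p=\log5+o(1)$. Let $\mathcal S$ be the set of squarefree positive integers coprime to $\mathcal P$, and let $\omega_I(n)$ be the number of primes in $I$ that divide $n$. For $n\in\mathcal S$ define
$$z_n=\begin{cases}1,&n\le X^\alpha,\\ \omega_I(n)/(1+\log5),&X^\alpha<n\le X^\beta,\end{cases}$$
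and put $z_n=0$ for all other $n$. Thus $0\le z_n\ll1$. With $\mu_2=\mu*\mu$, set
$$y_n=\mu(n)z_n,\qquad x_m=\sum_e\frac{\mu_2(e)}e\,y_{em}.\tag{4.1}$$
The coefficients $x_m$ are supported on $\mathcal S\cap[1,X^\beta]$ and are $O(\log^2X)$. The mollifier is $M=BM_0$, where
$$B(f)=\prod_{p\le P}\Big(1-\frac{\lambda_f(p)}{\sqrt p}+\frac1p\Big),\qquad M_0(f)=\sum_m\frac{x_m\lambda_f(m)}{\sqrt m}.$$

For a fixed $\ell\mid\mathcal P^\infty$ and arbitrary positive integers $u_1,u_2$, write
$$a_l=\sum_{\ell m_1m_2=l}y_{u_1m_1}y_{u_2m_2}.\tag{4.2}$$
The next lemma is the only place where the zero-free half-plane is used.

**Lemma 6.** *Let $E=X^{0.21(1-\Theta)}$. Uniformly in $u,u_1,u_2,h$ and in $x,d\le X^3$,*
$$\sum_{\substack{m\le x\\ m\equiv h\ (d)}}y_{um}\ll X^\varepsilon x^\Theta E,\qquad\sum_{\substack{l\le x\\ l\equiv h\ (d)}}a_l\ll X^\varepsilon x^\Theta E^2,\qquad\sum_{l\le x}a_l\tau(l)\ll X^\varepsilon x^\Theta E^2.$$

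*Proof.* By Littlewood's standard argument (the Borel–Carathéodory and three circles theorems), the hypothesis gives $1/L(s,\chi)\ll(d(2+|\Im s|))^\varepsilon$ for every $\chi$ modulo $d$ and $\Re s\ge\Theta+\varepsilon$.

Let $\psi$ be such a character $\chi$, or the function $\tau$. The series $\sum_{(m,v)=1}\mu(m)\psi(m)m^{-s}$ equals $L(s,\chi)^{-1}$, respectively $\zeta(s)^{-2}$, times an Euler product that is holomorphic and $O(v^\varepsilon)$ in $\Re s\ge\Theta$. Perron's formula therefore gives
$$\sum_{m\le t,\ (m,v)=1}\mu(m)\psi(m)m^{-s}\ll X^\varepsilon\qquad(\Re s=\Theta;\ \ t,v,|s|\le X^{O(1)}).\tag{4.3}$$

Put $\mathcal Y_u(s,\psi)=\sum_my_{um}\psi(m)m^{-s}$. Split this sum at $um=X^\alpha$. In the upper range write $\omega_I(um)=\omega_I(u)+\sum_{p\in I,\,p\mid m}1$, and substitute $m=pm'$ in the last term. Then (4.3) gives, for $\Re s=\Theta$ and $|s|\le X^{O(1)}$,
$$\mathcal Y_u(s,\psi)\ll X^\varepsilon\Big(1+\sum_{p\in I}p^{-\Theta}\Big)\ll X^\varepsilon E.\tag{4.4}$$

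For the second assertion, write $m_i=g_im_i'$ with $g_i=(m_i,d)$. As $m_i$ is squarefree, $(m_i',d)=1$. The solutions $t\in(\mathbb Z/d\mathbb Z)^\times$ of $\ell g_1g_2t\equiv h\pmod d$ form either the empty set or a coset of a subgroup. Their indicator is thus a combination of characters modulo $d$ whose coefficients have absolute sum at most $1$. Apply Perron's formula on $\Re s=\Theta$ to
$$(\ell g_1g_2)^{-s}\,\mathcal Y_{u_1g_1}(s,\chi)\,\mathcal Y_{u_2g_2}(s,\chi),$$
use (4.4), and sum over $g_1,g_2\mid d$. The first assertion follows in the same way, with one variable.

For the third assertion, use
$$\tau(m_1m_2)=\sum_{e\mid(m_1,m_2)}\mu(e)\tau(m_1/e)\tau(m_2/e).\tag{4.5}$$
It gives
$$\sum_la_l\tau(l)l^{-s}=\tau(\ell)\ell^{-s}\sum_e\mu(e)e^{-2s}\,\mathcal Y_{u_1e}(s,\tau)\,\mathcal Y_{u_2e}(s,\tau).$$
Since $2\Theta>1$, Perron's formula and (4.4) apply again. ∎

**Lemma 7.** $\mathbb E[M_0^2]\ll\log^5X$.

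*Proof.* The diagonal in (2.1) gives $\sum x_m^2/m\ll\log^5X$. The remainder is
$$8\pi^2\sum_{q\mid c}c^{-2}\sum_{m,n}x_mx_nS(m,n;c)\,\mathcal J(4\pi\sqrt{mn}/c).$$
In (L) this is $O(X^{2\beta-3+\varepsilon})$ by Weil's bound.

In (W), Lemma 3 restricts us to $c\ll X^\delta$. Fix $c$, $n$ and the class of $m$ modulo $c$, and use $|S(m,n;c)|\le c$. By (4.1) and Lemmas 3 and 6, the total is
$$\ll X^{\delta+\beta-2+\varepsilon}X^{\beta\Theta}E=X^{3\delta-4\delta(\beta-0.21)+\varepsilon}=o(1).\qquad∎$$

## 5. A correlation estimate

For a parameter $D\ge1$ and $n\ne0$, define
$$\tau^\sharp(n)=\sum_{c\le D}\frac{r_c(n)}c\Big(\log\frac{|n|}{c^2}+2\gamma\Big),\qquad\tau^\flat(n)=\tau(n)-\tau^\sharp(n).$$
Set both functions equal to $0$ at $n=0$. Both are $O((D|n|)^\varepsilon)$. Expanding the Ramanujan sum gives
$$\tau^\sharp(n)=\sum_{d\mid n,\ d\le D}g_d(n),\qquad g_d(n)=\sum_{e\le D/d}\frac{\mu(e)}e\Big(\log\frac{|n|}{d^2e^2}+2\gamma\Big),\tag{5.1}$$
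where $g_d(0)=0$. If $D\le H$, then $\|g_d\|\ll\log^2(2H)$ on $[-H,H]$.

**Lemma 8.** *Let $D\le H^{1/3}$, and let $p_1,p_2\le H^{1/6}$ be primes, possibly equal. Suppose that $|h_i|\le H$, that $p_i\nmid h_i$, and that $(p_1,h_1)\ne(p_2,h_2)$ as ordered pairs. If $J$ is an interval of integers on which $|p_im-h_i|\le H$ for $i=1,2$, then*
$$\sum_{m\in J}\tau^\flat(p_1m-h_1)\,\tau^\flat(p_2m-h_2)\ll H^\varepsilon\Big(\frac{|J|}D+H^{5/6}\Big).$$

*Proof.* We first estimate $\tau^\flat$ in a progression. The mean of $r_c(n)$ over $n\equiv a\pmod Q$ is $r_c(a)$ if $c\mid Q$, and $0$ otherwise. The divisor formula for $r_c$ then shows that
$$\sum_{1\le n\le x,\ n\equiv a\,(Q)}r_c(n)=\frac xQ\,r_c(a)1_{c\mid Q}+O\Big(\sum_{d\mid c}d\Big).$$
By partial summation, $\tau^\sharp$ reproduces the terms $c\le D$ of the main term in (A), with error $O(DH^\varepsilon)$ for $x\le H$. Hence, for $Q\le H$ and any interval $\mathcal I\subset[-H,H]$,
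$$\sum_{\substack{n\in\mathcal I\\ n\equiv a\,(Q)}}\tau^\flat(n)\ll H^\varepsilon\Big(\frac{|\mathcal I|}Q\sum_{c\mid Q,\ c>D}\frac{(c,a)}c+H^{1/3}+Q^{1/2}\Big).\tag{5.2}$$

The integer $\Delta=p_2h_1-p_1h_2$ is non-zero. Otherwise $p_1\mid p_2h_1$, which forces $p_1=p_2$ and then $h_1=h_2$.

Expand the first factor of the correlation by means of
$$\tau^\flat(n)=\sum_{d\mid n,\ d\le\sqrt H}\big(1_{d^2<|n|}+1_{d^2\le|n|}-g_d(n)\big)\qquad(|n|\le H).$$
The bracket has norm $O(\log^2H)$, and we remove it by partial summation.

If $d\mid p_1m-h_1$, then $p_1\nmid d$, so $m$ lies in a single class modulo $d$. Therefore $n=p_2m-h_2$ runs through a class $a$ modulo $Q=p_2d$, in an interval of length at most $p_2|J|$. This class satisfies $p_2\nmid a$ and $p_1a\equiv\Delta\pmod d$.

Apply (5.2). Since $Q\le H^{2/3}$, its last two terms contribute $O(H^{5/6+\varepsilon})$ after summation over $d$.

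For the first term, write $c\mid p_2d$ as $c=ec'$ with $e\in\{1,p_2\}$ and $c'\mid d$. Then $(c,a)=(c',a)\le(c',\Delta)$. So the first term contributes at most
$$H^\varepsilon|J|\sum_{e\in\{1,p_2\}}\ \sum_{d\le\sqrt H}\frac1d\sum_{\substack{c'\mid d\\ c'>D/e}}\frac{(c',\Delta)}{ec'}\ \ll\ H^\varepsilon|J|\sum_{e\in\{1,p_2\}}\frac1e\sum_{c'>D/e}\frac{(c',\Delta)}{c'^2}.$$
For every $t>0$ we have $\sum_{c'>t}(c',\Delta)/c'^2\le2\tau(\Delta)/t$. The last expression is therefore $O(H^\varepsilon|J|/D)$. ∎

## 6. The off-diagonal terms

**Proposition 9.** *There is $\eta=\eta(\alpha,\delta)>0$ such that the coefficients (4.2) satisfy, uniformly in $u_1$ and $u_2$,*
$$\sum_l\frac{a_l\mathcal R(l)}l\ll_\ell X^{-\eta}.$$

*Proof.* We have $a_l\ll X^\varepsilon$, and $a_l=0$ for $l>\ell X^{2\beta}$. Split the sum into ranges $l\sim L$, with $L=2^j\ell X^{2\alpha}$ and $j\in\mathbb Z$. In every range that occurs,
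$$N=L/X^2\ll X^{2\delta}\le X^{0.04}.$$
Apply Proposition 5 to the coefficients $a_lL/l$, and absorb $L/l$ into $w_h$. The error term is $O(LX^{-0.001+\varepsilon})$. It remains to prove
$$\sum_h\sum_{l\sim L}a_lw_h(l)\tau(l-h)\ll LX^{-\eta}.\tag{6.1}$$

If $j<0$, then $N\ll X^{2\alpha-2}$, and (6.1) follows directly from (3.2). So assume $L\ge\ell X^{2\alpha}$. Then
$$L^\Theta E^2=L\,(X^{0.42}/L)^{4\delta}\le LX^{-6.3\delta}.\tag{6.2}$$
By Lemma 6, the term $h=0$ is $O(N^{1/2}LX^{-6.3\delta+\varepsilon})$, which is acceptable. For $h\ne0$, write $\tau=\tau^\sharp+\tau^\flat$ with
$$D=X^{4.2\delta}.$$

**The contribution of $\tau^\sharp$.** By (5.1), Lemma 6 and (6.2), it is
$$\sum_{h\ne0}\sum_{d\le D}\ \sum_{\substack{l\sim L\\ l\equiv h\,(d)}}a_lw_h(l)g_d(l-h)\ll NDLX^{-6.3\delta+\varepsilon}\ll LX^{-0.1\delta+\varepsilon}.$$

**The contribution of $\tau^\flat$.** This is $\sum_la_lF(l)$, where
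$$F(l)=1_{l\sim L}\sum_{h\ne0}w_h(l)\tau^\flat(l-h)\ll X^\varepsilon N.$$
Let $F_p(l)$ denote the same sum restricted to $p\nmid h$.

In a non-zero term of (4.2) with $l\sim L$, we have $m_1m_2>X^{2\alpha}$. Hence $u_1u_2<X^{2\beta-2\alpha}\le X^{0.042}$, so neither $u_i$ has a prime factor in $I$. Moreover, either $u_1m_1>X^\alpha$, or $u_1m_1\le X^\alpha<u_2m_2$. We treat the terms of the first kind. Those of the second kind are treated in the same way with the indices exchanged.

For $X^\alpha<u_1m_1\le X^\beta$, the definition of $y$ gives
$$y_{u_1m_1}=-\frac1{1+\log5}\sum_{\substack{m_1=pm'\\ p\in I,\ p\nmid m'}}\mu(u_1m')\,1_{\mathcal S}(u_1m').$$
We drop the condition $p\nmid m'$, which adds only terms with $p^2\mid l$. We also replace $F$ by $F_p$. The total cost is
$$\ll X^\varepsilon N\sum_{p\in I}\frac L{p^2}+X^\varepsilon\sum_{h\ne0}\|w_h\|\sum_{p\in I,\ p\mid h}\frac Lp\ \ll\ NLX^{-0.042+\varepsilon}\ \ll\ LX^{-0.002+\varepsilon}.$$
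What remains is
$$\ll\sum_{m',m_2}\Big|\sum_{p\in I\cap J(m')}F_p(p\,\ell m'm_2)\Big|,$$
where $J(m')$ is an interval depending on $m'$.

Split the primes into dyadic ranges $p\sim R$ with $X^{0.042}\le R\le X^{0.21}$. Detect the interval $J(m')\cap(R,2R]$ by Fourier inversion on $\mathbb R/\mathbb Z$. Its Fourier transform is $O(\min(R,|\theta|^{-1}))$ for $|\theta|\le1/2$, uniformly in $m'$, and this bound has integral $O(\log X)$. After grouping $m=\ell m'm_2$, it suffices to bound, uniformly in $R$ and $\theta$,
$$\Sigma=\sum_{m\le2L/R}\Big|\sum_{p\in I,\ p\sim R}e^{2\pi ip\theta}F_p(pm)\Big|.$$

By Cauchy's inequality,
$$\Sigma^2\le\frac{2L}R\sum_{p_1,p_2}\ \sum_{p_1\nmid h_1,\ p_2\nmid h_2}\Big|\sum_{m:\ p_1m\sim L,\ p_2m\sim L}w_{h_1}(p_1m)\overline{w_{h_2}(p_2m)}\,\tau^\flat(p_1m-h_1)\tau^\flat(p_2m-h_2)\Big|.$$
The terms with $p_1=p_2$ and $h_1=h_2$ contribute $\ll X^\varepsilon L\sum_{h\ne0}\|w_h\|^2\ll X^\varepsilon LN$ to the fourfold sum. To the other terms we apply partial summation and Lemma 8 with $H=3LX^{0.055}$. The size conditions in that lemma hold because $H\ge X^{2}$, $D\le X^{0.084}$ and $p_i\le X^{0.21}$. We obtain
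$$\Sigma^2\ll X^\varepsilon\frac LR\Big(LN+R^2N^2\Big(\frac L{RD}+H^{5/6}\Big)\Big)=X^\varepsilon L^2\Big(\frac NR+\frac{N^2}D+\frac{N^2RH^{5/6}}L\Big).$$
Here $N/R\ll X^{-0.002}$ and $N^2/D\ll X^{-0.2\delta}$. Since $L=NX^2$, the last term is
$$\ll N^{11/6}X^{0.21+0.046-1/3}\ll X^{-0.004}.$$
This proves (6.1). ∎

## 7. The mollified moments

To prepare for the removal of the harmonic weights, put
$$\Pi(f)=\sum_{d\mid\mathcal P^P}\frac{\lambda_f(d^2)}d=\prod_{p\le P}\sum_{j=0}^P\frac{\lambda_f(p^{2j})}{p^j}.$$
If $\lambda_f(p)=2\cos\theta$, the complete local series equals $(1+1/p)|1-e^{2i\theta}/p|^{-2}\ge2/3$. Its tail is at most $\sum_{j>P}(2j+1)2^{-j}<2/3$. Hence $\Pi(f)>0$.

Set
$$\rho=\prod_{p\le P}\Big(1-\frac1p\Big),\qquad\rho'=\rho\prod_{p>P}\Big(1-\frac1{p^2}\Big),\qquad\nu=\frac{\log5}{1+\log5}=0.6167\ldots,$$
and $A_j=\alpha^j+\nu(\beta^j-\alpha^j)$ for $j=1,2$.

**Proposition 10.** *As $X\to\infty$,*
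$$\mathbb E[\Pi ML_f]=(2\kappa\rho'A_1+o(1))\log X,\qquad\mathbb E[\Pi M^2L_f^2]\le\big(4\kappa\rho\rho'(A_1+A_2)+o(1)\big)\log^2X.$$

*Proof.* **Mean values of $z_n$.** The set $\mathcal S$ has density $\rho'$. If $e$ is a product of at most two distinct primes of $I$ and $t\ge X^\alpha$, then $\mathcal S$ contains $(\rho'+o(1))t/e$ multiples of $e$ up to $t$, uniformly in $e$ and $t$. So on $\mathcal S\cap[1,t]$ the functions $\omega_I$ and $\omega_I^2$ have means $\log5+o(1)$ and $\log5+\log^25+o(1)$.

By partial summation, uniformly for $\alpha\le s\le\beta$, and for both $j=1$ and $j=2$,
$$\sum_{X^\alpha<n\le X^s}\frac{z_n^j}n=\big(\rho'\nu(s-\alpha)+o(1)\big)\log X.\tag{7.1}$$
Consequently
$$\sum_n\frac{z_n^j}n=(\rho'A_1+o(1))\log X,\qquad\sum_n\frac{z_n\log n}n=\Big(\frac{\rho'A_2}2+o(1)\Big)\log^2X.\tag{7.2}$$

**Small primes.** By the Hecke relations, for $j=1,2$ there are fixed finite expansions
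$$\Pi B^j=\sum_{\ell\mid\mathcal P^\infty}\frac{b_j(\ell)\lambda_f(\ell)}{\sqrt\ell}.$$
Regard the $\lambda(p)$, $p\le P$, as independent Sato–Tate variables. Then the $\lambda(\ell)$, $\ell\mid\mathcal P^\infty$, are orthonormal, and
$$\langle\Pi,1\rangle=1,\qquad B^{-1}=\sum_\ell\frac{\lambda(\ell)}{\sqrt\ell},\qquad\rho B^{-2}=\sum_\ell\frac{\tau(\ell)\lambda(\ell)}{\sqrt\ell}.$$
Taking the inner product of $\Pi B^j$ with $B^{-j}$ gives
$$\sum_\ell\frac{b_1(\ell)}\ell=1,\qquad\sum_\ell\frac{b_2(\ell)\tau(\ell)}\ell=\rho.\tag{7.3}$$

**The first moment.** Lemma 4 and (7.3) give $\mathbb E[\Pi ML_f]=2\kappa\sum_mx_m/m+o(1)$. Since $1*\mu_2=\mu$, we have
$$\sum_m\frac{x_m}m=\sum_n\frac{\mu(n)y_n}n=\sum_n\frac{z_n}n.$$
Now apply (7.2).

**The second moment.** All integers in the mollifier are coprime to $q$, since $X^\beta<q$ in case (L). The Hecke relations and (3.1) give, with $l=\ell m_1m_2$,
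$$\mathbb E[\Pi M^2L_f^2]=\sum_\ell b_2(\ell)\sum_{d,m_1,m_2}\frac{x_{dm_1}x_{dm_2}}{d\,l}\Big(2\kappa\tau(l)\big(\log(X^2/l)+C_0\big)+\mathcal R(l)\Big).$$
In the part containing $\mathcal R$, insert (4.1) twice, with variables $e_1,e_2$. Apply Proposition 9 with $u_i=de_i$. The sums over $d,e_1,e_2$ cost $O(\log^5X)$, so this part is $o(1)$.

For the other part, define
$$T(s)=\sum_{d,m_1,m_2}\frac{x_{dm_1}x_{dm_2}\tau(m_1m_2)}{d\,(m_1m_2)^{1+s}}=\sum_n\frac1n\prod_{p\mid n}\Big(1-\frac1{p^{1+2s}}\Big)\Big(\sum_m\frac{\tau(m)x_{mn}}{m^{1+s}}\Big)^2.$$
The second expression follows from (4.5). By (7.3),
$$\mathbb E[\Pi M^2L_f^2]=2\kappa\rho\big(2T(0)\log X+T'(0)\big)+O(T(0))+o(1).\tag{7.4}$$

The identities $\tau*\mu_2=1_{\{1\}}$ and $(\tau\log)*\mu_2=2\Lambda$ give
$$\sum_m\frac{\tau(m)x_{mn}}m=y_n,\qquad\sum_m\frac{\tau(m)x_{mn}\log m}m=2\sum_p\frac{\log p}p\,y_{pn}.$$
Hence
$$T(0)=\sum_n\frac{\varphi(n)}{n^2}z_n^2\le(\rho'A_1+o(1))\log X.\tag{7.5}$$

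In $T'(0)$, differentiating the product over $p\mid n$ contributes
$$\ll\sum_{n\le X^\beta}\frac1n\sum_{p\mid n}\frac{\log p}p\ll\log X.$$
Since $y_ny_{pn}=-z_nz_{pn}\le0$, we obtain
$$T'(0)\le4\sum_{n,p}\frac{z_nz_{pn}\log p}{pn}+O(\log X).$$

Write $z_n=1+(z_n-1)$ in the double sum. The first part equals $\sum_nz_n(\log n)/n$, because $z$ is supported on squarefree integers.

In a non-zero term of the second part we have $X^\alpha<n\le X^\beta/p$ and $p\nmid n\mathcal P$. Then $p<X^{0.021}$, so $p\notin I$ and $z_{pn}=z_n$. The second part is therefore
$$\sum_{P<p<X^{\beta-\alpha}}\frac{\log p}p\sum_{\substack{X^\alpha<n\le X^\beta/p\\ p\nmid n}}\frac{z_n^2-z_n}n.$$
Dropping the condition $p\nmid n$ costs $O(\log X)$, and (7.1) then shows that the sum is $o(\log^2X)$. By (7.2),
$$T'(0)\le(2\rho'A_2+o(1))\log^2X.$$
Inserting this and (7.5) into (7.4) proves the proposition. ∎

## 8. Proof of Theorem 2

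Let $\mathcal G$ be the set of forms with $L_f\ge2(\log X)^{-2}$. Since $L_f\ge0$, and since $\Pi$ and $B$ are bounded, Lemma 7 gives
$$\mathbb E\big[\Pi\,|M|\,L_f\,1_{f\notin\mathcal G}\big]\ll(\log X)^{-2}(\log X)^{5/2}=o(\log X).$$
By Cauchy's inequality and Proposition 10,
$$\mathbb E[\Pi1_{\mathcal G}]\ \ge\ \frac{\mathbb E[\Pi ML_f1_{\mathcal G}]^2}{\mathbb E[\Pi M^2L_f^2]}\ \ge\ \kappa\,\frac{\rho'}\rho\,\frac{A_1^2}{A_1+A_2}-o(1).\tag{8.1}$$

Next we remove the harmonic weights. With $\mathcal H$ and $x$ as in (D), and $X$ large, write
$$\frac1{\zeta(2)}\sum_{de^2\le x}\frac{\lambda_f(d^2)}{de^2}-\Pi(f)=\sum_{d\le x}\frac{\gamma_d\lambda_f(d^2)}d.$$
Here $|\gamma_d|\le1$ for all $d$, and $\gamma_d=o(1)$ for $d\le P$. For $d,d'\le x$, Petersson's formula gives
$$\sum_{f\in\mathcal H}\omega_f\lambda_f(d^2)\lambda_f(d'^2)=1_{d=d'}+O(X^{-1}).$$
So the harmonic mean square of the difference is at most $1/P+o(1)$. By (D) and Cauchy's inequality,
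$$\frac{\#(\mathcal G\cap\mathcal H)}{\#\mathcal H}\ge\sum_{f\in\mathcal G\cap\mathcal H}\omega_f\Pi(f)-P^{-1/2}-o(1).\tag{8.2}$$

Let $\pi(X)$ denote the left side of (8.2) in case (L), and its average with the weights $\varpi_k$ in case (W). It does not depend on $P$ or $\alpha$. Combine (8.1) and (8.2), let $X\to\infty$, and then let $P\to\infty$ and $\alpha\to1$. Since $\rho'/\rho\to1$, we obtain
$$\liminf_{X\to\infty}\frac{\pi(X)}\kappa\ \ge\ \frac{(1+\nu\delta)^2}{2+3\nu\delta+\nu\delta^2}\ =\ \frac12+\frac{\nu\delta+\nu(2\nu-1)\delta^2}{4+6\nu\delta+2\nu\delta^2}\ \ge\ \frac12+0.151\,\delta.$$
The last step uses $\nu>0.6167$ and the fact that the final denominator is less than $4.075$.

In case (L), every form in $\mathcal G$ is even and has $L_f\ge(\log q)^{-2}$. Since $\#H_2^+(q)\sim\kappa\,\#H_2(q)$, this is the claim for prime level.

In case (W), take $\Psi\in C_c^\infty(0,1)$ with $0\le\Psi(t)\le t$. For large $K$ and $k/K$ in the support of $\Psi$, we have $2(\log K)^{-2}\ge(\log k)^{-2}$. Since $\#H_k(1)=k/12+O(1)$, the left side of Theorem 1(b) is at least
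$$\Big(\frac12+0.151\,\delta-o(1)\Big)\frac{K^2}{48}\int_0^1\Psi(t)\,dt.$$
The total number of forms with $k\le K$ and $4\mid k$ is asymptotic to $K^2/96$. Letting $\int\Psi\to1/2$ completes the proof of Theorem 2. ∎

For $\delta=1/50$ the bound is $0.50302$. Together with [OAI], this proves Theorem 1 and the Corollary.

## References

[ABL] E. Assing, V. Blomer, J. Li, *Uniform Titchmarsh divisor problems*, Adv. Math. 393 (2021).

[BF] O. Balkanova, D. Frolenkov, *Moments of L-functions and the Liouville–Green method*, J. Eur. Math. Soc. 23 (2021).

[CLM] V. Chandee, X. Li, M. B. Milinovich, *One-level densities of large even and odd orthogonal families of automorphic L-functions*, arXiv:2605.17012.

[DI] J.-M. Deshouillers, H. Iwaniec, *Kloosterman sums and Fourier coefficients of cusp forms*, Invent. Math. 70 (1982).

[Dr] S. Drappeau, *Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method*, Proc. London Math. Soc. 114 (2017).

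[Fe] S. Feng, *Zeros of the Riemann zeta function on the critical line*, J. Number Theory 132 (2012).

[Gu] J. Guo, *On the positivity of the central critical values of automorphic L-functions for GL(2)*, Duke Math. J. 83 (1996).

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[ILS] H. Iwaniec, W. Luo, P. Sarnak, *Low lying zeros of families of L-functions*, Publ. Math. IHÉS 91 (2000).

[IS] H. Iwaniec, P. Sarnak, *The non-vanishing of central values of automorphic L-functions and Landau–Siegel zeros*, Israel J. Math. 120 (2000), 155–177.

[KL] V. A. Kolyvagin, D. Yu. Logachev, *Finiteness of the Shafarevich–Tate group and the group of rational points for some modular abelian varieties*, Leningrad Math. J. 1 (1990).

[KM] E. Kowalski, P. Michel, *The analytic rank of $J_0(q)$ and zeros of automorphic L-functions*, Duke Math. J. 100 (1999).

[KMV] E. Kowalski, P. Michel, J. VanderKam, *Non-vanishing of high derivatives of automorphic L-functions at the center of the critical strip*, J. reine angew. Math. 526 (2000).

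[KS] H. Kim, P. Sarnak, *Refined estimates towards the Ramanujan and Selberg conjectures*, appendix to H. Kim, J. Amer. Math. Soc. 16 (2003).

[OAI] OpenAI, preprint on the quasi-Riemann hypothesis (the zero-free half-plane $\Re s>7/8$), version of 30 September 2026. The statement used here is reproduced in arXiv:2610.12234, Corollary 14.1.

[Pi] N. Pitt, *On an analogue of Titchmarsh's divisor problem for holomorphic cusp forms*, J. Amer. Math. Soc. 26 (2013).

[PV1] P. Pongsriiam, R. C. Vaughan, *The divisor function on residue classes I*, Acta Arith. 168 (2015), 369–381.

[PV2] P. Pongsriiam, R. C. Vaughan, *The divisor function on residue classes III*, Ramanujan J. 56 (2021), 697–719.

[Va] J. VanderKam, *The rank of quotients of $J_0(N)$*, Duke Math. J. 97 (1999).
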